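\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\T{{\mathbb T}}
\def\O{{\mathcal O}}
\def\CP{{\mathcal P}}
\def\CS{{\mathcal S}}
\def\CX{{\mathcal X}}
\def\ez{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\theoremstyle{definition}
\newtheorem*{thmq}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Hilbert bundles over the Riemann sphere]
{Holomorphic Hilbert bundles over the Riemann sphere and transitive triples of subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1978 Leiterer asked for a classification of holomorphic Hilbert bundles over the Riemann sphere. We prove that every such bundle has a triangular form, and that the isomorphism problem is equivalent to the similarity problem for pairs of operators. The main point is that a generic compact perturbation of a certain split bundle has only scalar endomorphisms. The same argument gives three closed subspaces of Hilbert space that no nonscalar operator leaves invariant. This settles Halmos's problem on the smallest transitive lattice.
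\end{abstract}

\maketitle

\section{Introduction}

By Grothendieck's theorem \cite{Gr}, a holomorphic vector bundle of finite rank over the Riemann sphere $\P$ is a direct sum of line bundles $\O(k)$. Two extensions of this to infinite rank form the background of the present paper. Following Lempert \cite{Le}, a holomorphic Banach bundle $E$ is called a compact perturbation of $F$ if there are locally defined, fiberwise Fredholm homomorphisms $E\to F$ whose differences are fiberwise compact.

\begin{thmq}[Gohberg \cite{G}]
A Banach bundle over $\P$ whose transition functions differ from the identity by compact operators is a direct sum of finitely many line bundles and a trivial bundle.
\end{thmq}

\begin{thmq}[Kim \cite{K}]
Over a compact complex manifold $X$ with $H^1(X,\O)=0$, a compact perturbation of a trivial Banach bundle is a direct sum of a bundle of finite rank and a trivial bundle.
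\end{thmq}

From now on Hilbert spaces are separable, operators are bounded, and a Hilbert bundle is a holomorphic Banach bundle whose fibers are Hilbert spaces. In general a Hilbert bundle over $\P$ is not a sum of bundles $\O(k)\otimes B_k$. The transition function
$\left(\begin{smallmatrix} I&zK\\0&z^2I\end{smallmatrix}\right)$
gives a counterexample as soon as the range of $K$ is not closed. Such examples, and criteria for splitting, are due to Gohberg and Leiterer, see \cite{GL} and \cite{Li}. In 1978 Leiterer \cite{Li} posed the problem of classifying all Hilbert bundles over $\P$. Equivalently, one is to classify the invertible holomorphic operator functions on the unit circle up to Wiener--Hopf equivalence. Our answer begins with a normal form.

\begin{thm}\label{thm1}
Every Hilbert bundle $E\to\P$ has, for some integers $a\le b$, a filtration by holomorphic subbundles
\begin{align}\label{filt}
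0=E_{a-1}\subset E_a\subset\dots\subset E_b=E,\qquad E_k/E_{k-1}\cong\O(k)\otimes B_k,
\end{align}
where the $B_k$ are Hilbert spaces, possibly zero. Moreover, $E$ is given by an upper triangular transition function $(A_{jk})$ on $B_a\oplus\dots\oplus B_b$ with $A_{kk}=z^kI$ and $A_{jk}=\sum_{j<l<k}z^lA_{jkl}$ for $j<k$.
\end{thm}

We call the least possible value of $b-a$ the width of $E$. Let $\CP$ be the category of pairs $(X,Y)$ of operators on a Hilbert space. A morphism $(X,Y)\to(X',Y')$ is an operator $t$ with $tX=X't$ and $tY=Y't$, so that isomorphism in $\CP$ is simultaneous similarity. All functors below are linear.

\begin{thm}\label{thm2}
\begin{enumerate}[(a)]
\item After a twist by a line bundle, a Hilbert bundle over $\P$ of width at most $2$ is given by a block diagonal transition function with blocks $1$, $z$, $z^2$, and $\left(\begin{smallmatrix}1&\ez_nz\\0&z^2\end{smallmatrix}\right)$, $\ez_n>0$. If it is indecomposable, it is a line bundle.
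\item There is a fully faithful functor from $\CP$ to the Hilbert bundles over $\P$ of width at most $3$.
\item For each $a$ there is a fully faithful functor to $\CP$ from the Hilbert bundles over $\P$ that have a filtration \eqref{filt} starting at $a$.
\end{enumerate}
\end{thm}

This is the sense in which we solve Leiterer's problem. By (c), the similarity class of a pair of operators is a complete invariant of a bundle. By (b), no simpler answer exists: any classification of bundles of width $3$ classifies all pairs of operators. In particular there are indecomposable Hilbert bundles of infinite rank over $\P$, and the commutant of any pair of operators is the endomorphism algebra of a bundle. By (a), the number $3$ cannot be lowered.

The proof of (b) also solves an older problem. A family of closed subspaces of an infinite dimensional Hilbert space is transitive if the only operators leaving all of them invariant are the scalars. The question of how small a transitive lattice can be goes back to Halmos \cite{H2}, where an example with five nontrivial elements appears. Harrison, Radjavi, and Rosenthal \cite{HRR} found one with four, and two never suffice. Hadwin, Longstaff, and Rosenthal \cite{HLR} obtained smaller examples with subspaces that are not closed. The case of three closed subspaces is listed as open by Enomoto and Watatani \cite{EW}, together with the weaker question of whether an infinite dimensional system of three subspaces can be indecomposable. We know of no later solution. A morphism of triples of closed subspaces will mean an operator $g$ with $gM_i\subset M_i'$ for $i=1,2,3$.

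\begin{thm}\label{thm3}
\begin{enumerate}[(a)]
\item An infinite dimensional Hilbert space contains a transitive triple $M_1,M_2,M_3$ of closed subspaces such that $M_i\cap M_j=0$ and $M_i+M_j$ is dense for $i\ne j$.
\item There is a fully faithful functor from $\CP$ to triples of closed subspaces.
\end{enumerate}
\end{thm}

Our method comes from Kim's proof, which has two steps. First, evaluating a well chosen space of global sections produces a trivial subbundle \cite[Proposition 5.2]{K}. Second, the class of the resulting extension involves only finitely many vectors of the fiber, and these split off a bundle of finite rank \cite[Theorem 4.2, Proposition 5.3]{K}.

We prove Theorem \ref{thm1} by iterating the first step. Since evaluation is no longer Fredholm, the sections are chosen by a spectral cutoff. For Theorem \ref{thm2} we turn the second step into an approximation scheme. Extensions of $\O(3)\otimes\ell^2$ by $\O\otimes\ell^2$ are given by pairs of operators. Pairs of finite rank are dense among compact pairs, and each of them splits off a bundle of finite rank, whose endomorphisms are known from Grothendieck's theorem. A slight enlargement of that summand suppresses a prescribed matrix coefficient of all endomorphisms, and Baire's theorem finishes the argument. Thus the theorems of Gohberg and Kim have no analogue for compact perturbations of $(\O\oplus\O(3))\otimes\ell^2$.

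Several further ingredients are borrowed. Describing bundles by linear pencils is classical, going back to Kronecker. The spectral cutoff resembles the reduction of exactly controllable systems in \cite{Ec}. Weak compactness is combined with Baire category as in Halmos's work on irreducible operators \cite{H1}. Building a full embedding from two objects with no morphisms between them is a standard device of representation theory, see \cite{R}.

\section{Basic Notions}\label{sec:basic}

By Bungart's theorems \cite{Bu}, a Banach bundle over a Stein manifold has no higher cohomology, and it is holomorphically trivial if it is topologically trivial. Hence a Hilbert bundle $E\to\P$ is given by a single transition function $A$. This function is holomorphic near the unit circle $\T$, and its values are invertible operators on a Hilbert space $B$.

A subscript $+$ will indicate a function holomorphic near $\{|z|\le1\}$, and a subscript $-$ one holomorphic near $\{1\le|z|\le\infty\}$. Sections of $E$ are pairs $(f_+,f_-)$ with $f_+=Af_-$. Homomorphisms to the bundle given by $A'$ are pairs $(g_+,g_-)$ with
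\[g_+A=A'g_-.\]
The twist $E(k)=E\otimes\O(k)$ is given by $z^kA$. The group $H^1(E)$ is the space of $B$-valued holomorphic germs along $\T$ modulo those of the form $f_+-Af_-$, and $H^2(E)=0$. By Cauchy estimates, $\Gamma(E)=H^0(E)$ is a Hilbert space in the $L^2$ norm of any hermitian metric, and evaluation at a point is bounded. We shall freely use the formula
\[H^q(\O(k)\otimes B)=H^q(\O(k))\otimes B.\]
It is a case of \cite[Theorem 4.2]{K}, and on $\P$ it can be read off from Laurent series.

Closed subspaces of a Hilbert space are complemented. Therefore a homomorphism of Hilbert bundles that is injective with closed range on each fiber has a Hilbert bundle as its cokernel. For the same reason a fiberwise exact sequence $0\to E'\to E\to E''\to0$ splits holomorphically near each point, hence over discs, and gives a long exact cohomology sequence.

We write
\[E\ge a\ \text{ if }H^1(E(-a-1))=0,\qquad E\le b\ \text{ if }H^1(E^*(b-1))=0.\]
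For $E=\O(k)\otimes B$, $B\ne0$, these conditions mean $k\ge a$ and $k\le b$. They are preserved by extensions, and they persist when $a$ decreases or $b$ increases. In particular, \eqref{filt} implies $a\le E\le b$.

\begin{lem}\label{bounded}
For every Hilbert bundle $E\to\P$ there are integers $a\le b$ with $a\le E\le b$.
\end{lem}

\begin{proof}
Since we can also apply the result to $E^*$, it is enough to find $k$ with $H^1(E(k))=0$. For a Laurent series $h=\sum h_jz^j$ put $\norm{h}_r=\sum\norm{h_j}r^{|j|}$. Fix $r_0>1$ with $\norm{A^{\pm1}}_{r_0}<\infty$. Write $A^{-1}=p+q$, where $p$ collects the powers $z^j$ with $j\le k$. If $k$ is large, then $\norm{A}_{r_0}\norm{q}_{r_0}\le1/2$.

A germ $h$ along $\T$ has $\norm{h}_r<\infty$ for some $r\in(1,r_0]$. Split it as $h=h_++h_-$ into nonnegative and negative powers. Then
\[h=h_++z^kA\,(z^{-k}ph_-)+Aqh_-.\]
Here $z^{-k}ph_-$ contains only negative powers, and $\norm{Aqh_-}_r\le\norm{h}_r/2$. Repeating this with the remainder $Aqh_-$ and summing, we obtain $h=f_++z^kAf_-$.
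\end{proof}

\section{Triangular Form}\label{sec:tri}

In this section we describe bundles by pencils of operators, and then prove Theorem \ref{thm1}. Let $S,T:U\to V$ be operators between Hilbert spaces. We call $(S,T)$ nonsingular if $\zeta_0S+\zeta_1T$ is bounded below for every $(\zeta_0,\zeta_1)\ne0$. As $\P$ is compact, this is an open condition in the operator norm. A nonsingular pencil defines a Hilbert bundle $C=C(S,T)$ by the exact sequence
\begin{align}\label{pencil}
0\longrightarrow\O(-1)\otimes U\xrightarrow{\ \zeta_0S+\zeta_1T\ }\O\otimes V\longrightarrow C\longrightarrow0.
\end{align}

\begin{lem}\label{pencils}
\begin{enumerate}[(a)]
\item Suppose $E\ge0$. Let $U=\Gamma(E(-1))$ and $V=\Gamma(E)$, and let $S,T$ be multiplication by the homogeneous coordinates $x_1$ and $-x_0$. Then $(S,T)$ is nonsingular, and evaluation of sections gives $C(S,T)\cong E$.
\item For any nonsingular pencil, $C(S,T)\ge1$ if and only if $SU+TU=V$.
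\item For any nonsingular pencil and $b\ge0$, $C(S,T)\le b$ if and only if the transposed map
\[\zeta_0S^t+\zeta_1T^t:H^0(\O(b-1))\otimes V^*\to H^0(\O(b))\otimes U^*\]
is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The section $\zeta_0x_1-\zeta_1x_0$ of $\O(1)$ vanishes exactly at $p=[\zeta_0:\zeta_1]$. Multiplication by it gives the exact sequence
\[0\to U\xrightarrow{\ \zeta_0S+\zeta_1T\ }V\to E_p\to H^1(E(-1))=0,\]
in which the third arrow is evaluation at $p$.

(b) By \eqref{pencil}, $H^1(C(-2))$ is the cokernel of
\[H^1(\O(-3))\otimes U\to H^1(\O(-2))\otimes V.\]
In the basis of $H^1(\O(-3))$ dual to $\zeta_0,\zeta_1$, this map is $(u_0,u_1)\mapsto Su_0+Tu_1$.

(c) Dualize \eqref{pencil} and twist by $\O(b-1)$. Since $H^1(\O(b-1))=0$, the cokernel of the given map is $H^1(C^*(b-1))$.
\end{proof}

\begin{prop}\label{cut}
If $0\le E\le b$ and $b\ge1$, then $E$ has a trivial subbundle whose quotient $E'$ satisfies $1\le E'\le b$.
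\end{prop}

\begin{proof}
Write $E=C(S,T)$ as in Lemma \ref{pencils} (a). Let $V_0\subset V=\Gamma(E)$ be the spectral subspace of $SS^*+TT^*$ for the interval $[0,\ez^2]$. Let $Q$ be the orthogonal projection on $V'=V_0^\perp$, and put $S'=QS$, $T'=QT$. Then
\[\norm{S-S'}\le\ez,\qquad\norm{T-T'}\le\ez,\qquad S'S'^*+T'T'^*\ge\ez^2\ \text{ on }V'.\]
If $\ez$ is small, the pencil $S',T':U\to V'$ is therefore nonsingular. Set $E'=C(S',T')$. The last inequality gives $S'U+T'U=V'$, so $E'\ge1$ by Lemma \ref{pencils} (b).

The map in Lemma \ref{pencils} (c) is surjective for $(S,T)$. Surjective operators form an open set, so for small $\ez$ it is also surjective for $(S',T')$, regarded as a pencil into $V$. The latter map factors through the restriction $V^*\to V'^*$. Hence $E'\le b$.

Finally, the identity of $U$ and the projection $Q$ map the sequence \eqref{pencil} of $E$ onto that of $E'$. Comparing fibers, we see that
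\[0\to\O\otimes V_0\to E\to E'\to0\]
is exact, the first map being evaluation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{bounded} it suffices to show that $a\le E\le b$ implies \eqref{filt} with the same $a$ and $b$. We use induction on $b-a$, and twist so that $a=0$. If $b=0$, then Lemma \ref{pencils} (a) and (c) give $U=0$, so $E$ is trivial. If $b\ge1$, let $E_0$ be the subbundle of Proposition \ref{cut}, and take the preimage of a filtration of $E'$.

The filtration splits over discs. Hence $E$ has an upper triangular transition function with $A_{kk}=z^kI$. For $j<k$, multiply it on the left by $I+g_+$ and on the right by $I+g_-$, where $g_\pm$ have a single nonzero block, in position $(j,k)$. This adds $z^kg_++z^jg_-$ to $A_{jk}$, and otherwise changes only entries farther from the diagonal. Treating the entries in order of increasing $k-j$, we can thus remove from $A_{jk}$ all powers $z^l$ with $l\ge k$ or $l\le j$.
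\end{proof}

\section{Compact Perturbations of a Split Bundle}\label{sec:compact}

In this section we construct Hilbert bundles of infinite rank with only scalar endomorphisms. Let $H=\ell^2$, with standard basis $e_1,e_2,\dots$, and let $H_n$ be the span of $e_1,\dots,e_n$. Denote by $\CX$ the Banach space of pairs $K=(K_1,K_2)$ of compact operators on $H$. Let $E_K$ be the bundle with fiber $H\oplus H$ and transition function
\[A_K(z)=\begin{pmatrix}I&zK_1+z^2K_2\\0&z^3I\end{pmatrix}.\]
It is an extension of $\O(3)\otimes H$ by $\O\otimes H$, and a compact perturbation of their direct sum. We say that a property holds generically if it holds outside a countable union of closed nowhere dense sets.

\begin{thm}\label{simple}
For generic $K\in\CX$, every endomorphism of $E_K$ is a constant multiple of the identity. For generic $(K,K')\in\CX\times\CX$, every homomorphism $E_K\to E_{K'}$ is zero.
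\end{thm}

We begin with the pairs of finite rank. Say that $K$ has size $(m,n)$ if $K_1,K_2$ vanish on $H_n^\perp$ and take values in $H_m$. As in \cite[Proposition 5.3]{K}, the bundle then splits:
\begin{align}\label{split}
E_K=F_K\oplus(\O\otimes H_m^\perp)\oplus(\O(3)\otimes H_n^\perp).
\end{align}
Here $F_K$ is given by the restriction of $A_K$ to $H_m\oplus H_n$. It has rank $m+n$ and degree $3n$.

\begin{lem}\label{balance}
Let $K\in\CX$ and $\ez>0$. For all large $n$, there are $K',K''$ within $\ez$ of $K$, of sizes $(2n,n)$ and $(n,2n)$, such that
\[F_{K'}\cong\O(1)^{\oplus3n},\qquad F_{K''}\cong\O(2)^{\oplus3n}.\]
\end{lem}

\begin{proof}
Since $K$ is compact, its truncations of these sizes converge to it in norm. By a further small change we make the square matrices
\[(K_1'\ \ K_2'):H_n\oplus H_n\to H_{2n},\qquad
\begin{pmatrix}K_1''\\K_2''\end{pmatrix}:H_{2n}\to H_n\oplus H_n\]
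invertible. These matrices are the connecting maps
\[H^0(\O(1))\otimes H_n\to H^1(\O(-2))\otimes H_{2n},\qquad
H^0(\O)\otimes H_{2n}\to H^1(\O(-3))\otimes H_n,\]
whose kernels are $H^0(F_{K'}(-2))$ and $H^0(F_{K''}(-3))$. So the Grothendieck summands of $F_{K'}$ have degree at most $1$, and those of $F_{K''}$ degree at most $2$. Both bundles have rank $3n$, and their degrees are $3n$ and $6n$. The claim follows.
\end{proof}

Let $g=(g_+,g_-):E_K\to E_{K'}$ be a homomorphism. Since $A_K(z)$ and $A_{K'}(z)$ are invertible for all $z\ne0$, the relation $g_+A_K=A_{K'}g_-$ continues $g_+$ to $\C$ and $g_-$ to $\P\setminus\{0\}$. Put
\[\norm{g}=\max\Big(\sup_{|z|<2}\norm{g_+(z)},\ \sup_{|z|>1/2}\norm{g_-(z)}\Big).\]
Fix $|z_0|<1$, a number $N$, and nonzero vectors $u,v\in H\oplus H$ with finitely many nonzero coordinates. Let $Z=Z(z_0,u,v,N)$ be the set of $(K,K')$ for which some $g:E_K\to E_{K'}$ satisfies
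\begin{align}\label{bad}
\norm{g}\le N,\qquad|\ip{g_+(z_0)u}{v}|\ge1.
\end{align}

\begin{lem}\label{closed}
$Z$ is closed and nowhere dense in $\CX\times\CX$.
\end{lem}

\begin{proof}
Take a convergent sequence in $Z$ and corresponding homomorphisms. Apply Montel's theorem to their matrix entries. Along a subsequence, they converge pointwise in the weak operator topology to functions $g_\pm$ bounded by $N$. These are weakly holomorphic, hence holomorphic. The transition functions converge in norm, so the relation $g_+A_K=A_{K'}g_-$ passes to the limit, and so does \eqref{bad}. Thus $Z$ is closed.

By Lemma \ref{balance}, any point of $\CX\times\CX$ can be approximated by $(K,K')$ of finite sizes with
\[F_K\cong\O(2)^{\oplus3n},\qquad F_{K'}\cong\O(1)^{\oplus3n},\qquad u,v\in H_n\oplus H_n.\]
By \eqref{split}, the compression of $g:E_K\to E_{K'}$ to these summands is a homomorphism $F_K\to F_{K'}$, and therefore zero. Hence $\ip{g_+(z_0)u}{v}=0$ and $(K,K')\notin Z$.
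\end{proof}

\begin{lem}\label{diagonal}
If $u\perp v$, then $\{K:(K,K)\in Z\}$ is closed and nowhere dense in $\CX$.
\end{lem}

\begin{proof}
The set is closed by Lemma \ref{closed}. By Lemma \ref{balance}, it suffices to approximate by points outside it any $K$ of size $(2n,n)$ with $F=F_K\cong\O(1)^{\oplus3n}$ and $u,v\in H_{2n}\oplus H_n$. We identify fibers over $z_0$ with their images in the trivialization over $\{|z|\le1\}$. Let $\Lambda\subset F$ be the direct summand isomorphic to $\O(1)$ whose fiber over $z_0$ is $\C u$.

Given $w_1,w_2\in H_{2n}$, let $K^\ez$ be the pair of size $(2n,n+1)$ that agrees with $K$ on $H_n$ and has $K_i^\ez e_{n+1}=\ez w_i$. The bundle $F^\ez=F_{K^\ez}$ is an extension
\[0\to F\to F^\ez\to\O(3)\to0.\]
For $\ez=1$ its class is the image of $z^{-2}w_1+z^{-1}w_2$ under
\[H^1(\O(-3))\otimes H_{2n}\to H^1(F(-3)).\]
This map is onto, since the next term of the exact sequence is $H^1(\O)\otimes H_n=0$. As $z^{-2},z^{-1}$ span $H^1(\O(-3))$, we can choose $w_1,w_2$ so that the class is a nonzero element of $H^1(\Lambda(-3))\cong\C$. Then
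\[F^1\cong G\oplus\O(1)^{\oplus(3n-1)},\]
where $G$ is a nonsplit extension of $\O(3)$ by $\Lambda$. Thus $G\cong\O(2)^{\oplus2}$, and every endomorphism of $F^1$ preserves $G$.

Put $e=(0,e_{n+1})$. The fiber of $G$ over $z_0$ is spanned by $u$ and a vector $e+t$ with $t\in H_{2n}\oplus H_n$. For $\ez>0$, the constant operator that fixes $H_{2n}\oplus H_n$ and multiplies $e$ by $1/\ez$ is an isomorphism $F^1\to F^\ez$. Hence every endomorphism of $F^\ez$ preserves the span of $u$ and $e+\ez t$ over $z_0$.

Now let $g$ be an endomorphism of $E_{K^\ez}$ with $\norm{g}\le N$, and let $\tilde g$ be its compression to $F^\ez$. Then
\[\tilde g_+(z_0)u=\alpha u+\beta(e+\ez t),\qquad|\beta|=|\ip{g_+(z_0)u}{e}|\le N\norm{u}.\]
Both $u$ and $e$ are orthogonal to $v$, so
\[|\ip{g_+(z_0)u}{v}|\le\ez N\norm{u}\norm{t}\norm{v}.\]
For small $\ez$ this is less than $1$. Thus $(K^\ez,K^\ez)\notin Z$, while $K^\ez\to K$ as $\ez\to0$.
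\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
Let $z_0$ run over $1/2,1/3,\dots$, let $N$ run over the positive integers, and let $u,v$ run over the nonzero vectors with integer coordinates. This gives countably many sets $Z$.

Suppose $(K,K')$ lies in none of them. Since a homomorphism $g:E_K\to E_{K'}$ can be multiplied by a large constant, all the numbers $\ip{g_+(z_0)u}{v}$ must vanish. By the identity theorem, $g=0$.

Similarly, if $K$ avoids the sets of Lemma \ref{diagonal}, then every endomorphism $g$ of $E_K$ has $\ip{g_+(z_0)u}{v}=0$ whenever $u\perp v$. Take $(u,v)=(f,f')$ and $(f+f',f-f')$, with $f\ne f'$ basis vectors. This shows that $g_+(z_0)$ is a scalar. By the identity theorem $g=\lambda I$, where $\lambda$ is a holomorphic function on $\P$, hence a constant.
\end{proof}

\section{The Classification of Hilbert Bundles}\label{sec:class}

We now prove the three parts of Theorem \ref{thm2}. For part (b) we need some notation. Let $B,L,\hat L$ be Hilbert spaces, and $g:B\otimes L\to B\otimes\hat L$ an operator between Hilbert tensor products. The slice of $g$ at $l\in L$, $\hat l\in\hat L$ is the operator $\phi$ on $B$ defined by
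\[\ip{\phi x}{y}=\ip{g(x\otimes l)}{y\otimes\hat l}.\]
If all slices vanish, then $g=0$. If all slices are scalars, then $g=I\otimes t$ for an operator $t:L\to\hat L$. We also fix three operators $R_0,R_1,R_2$ on $H$ that are linearly independent modulo compact operators.

\begin{proof}[Proof of Theorem \ref{thm2} (a)]
After a twist, Theorem \ref{thm1} gives a transition function on $B_0\oplus B_1\oplus B_2$ whose only off-diagonal entry is $A_{02}=zK$. Constant changes of frame allow us to multiply $K$ on either side by invertible operators. Let $\varphi(s)$ be the largest number $2^j\le s$, $j\in\mathbb Z$, and put $\varphi(0)=0$. Then $|K|$ is the product of $\varphi(|K|)$ and an invertible operator. So we may assume that $|K|$ has an orthonormal basis of eigenvectors. The polar decomposition of $K$ now gives the block diagonal form. Each block defines a direct summand, and the blocks of rank two split by Grothendieck's theorem.
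\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} (b)]
By Theorem \ref{simple} and Baire's theorem, we can choose $K,K'$ so that $E_K$ and $E_{K'}$ have only scalar endomorphisms, and no nonzero homomorphisms in either direction. To a pair $(X,Y)$ on $L$ we assign the bundle $E(X,Y)$ with transition function
\[\begin{pmatrix}A_K\otimes I&\Xi\\0&A_{K'}\otimes I\end{pmatrix},\qquad
\Xi=\xi_0\otimes I+\xi_1\otimes X+\xi_2\otimes Y,\qquad
\xi_j=\begin{pmatrix}0&zR_j\\0&0\end{pmatrix}.\]
It is an iterated extension of bundles $\O\otimes B$ and $\O(3)\otimes B$. Hence $0\le E(X,Y)\le3$, and the width is at most $3$ by the proof of Theorem \ref{thm1}. A morphism $t$ in $\CP$ gives the constant homomorphism $I\otimes t$. This defines a faithful functor.

To see that it is full, let $g=(g^{ij})_{i,j=1,2}$ be a homomorphism $E(X,Y)\to E(\hat X,\hat Y)$. The slices of $g^{21}$ are homomorphisms $E_K\to E_{K'}$, so $g^{21}=0$. The slices of $g^{11}$ and $g^{22}$ are then endomorphisms of $E_K$ and $E_{K'}$. Therefore $g^{11}=I\otimes t_1$ and $g^{22}=I\otimes t_2$ with constant $t_1,t_2$. The remaining equation is
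\[(I\otimes t_1)\Xi-\hat\Xi(I\otimes t_2)=(A_K\otimes I)g^{12}_--g^{12}_+(A_{K'}\otimes I).\]
Its slice at $l,\hat l$ reads
\begin{align}\label{slice}
\lambda_0\xi_0+\lambda_1\xi_1+\lambda_2\xi_2=A_K\phi_--\phi_+A_{K'}.
\end{align}
Here $\phi_\pm$ are the slices of $g^{12}_\pm$, and $\lambda_0,\lambda_1,\lambda_2$ are the matrix coefficients at $l,\hat l$ of
\[t_1-t_2,\qquad t_1X-\hat Xt_2,\qquad t_1Y-\hat Yt_2.\]

Modulo compact operators, both $A_K$ and $A_{K'}$ equal $I\oplus z^3I$. So the upper right block of \eqref{slice} gives
\[z\sum\lambda_jR_j\equiv\psi_--z^3\psi_+\]
modulo compact operators, where $\psi_\pm$ is the upper right block of $\phi_\pm$. The right hand side has no term in $z^1$. Hence $\sum\lambda_jR_j$ is compact, and all $\lambda_j$ vanish. It follows that $t_1=t_2$ is a morphism in $\CP$. By \eqref{slice}, $\phi$ is now a homomorphism $E_{K'}\to E_K$. Thus $g^{12}=0$ and $g=I\otimes t_1$.
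\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} (c)]
After a twist we may assume $a=0$, so that $E\ge0$. Take $U,V,S,T$ from Lemma \ref{pencils} (a), and assign to $E$ the operators
\[X=\begin{pmatrix}0&0&0\\0&I&0\\0&0&2I\end{pmatrix},\qquad
Y=\begin{pmatrix}0&0&0\\I&0&0\\S&T&0\end{pmatrix}\]
on $U\oplus U\oplus V$. The morphisms between two such pairs are exactly the operators $\alpha\oplus\alpha\oplus\beta$ with $\beta S=S'\alpha$ and $\beta T=T'\alpha$.

A homomorphism $g:E\to E'$ gives such $\alpha,\beta$ by acting on sections. It is determined by $\beta$, because sections generate $E$. Conversely, $(\alpha,\beta)$ induces a homomorphism $g$ between the cokernels in \eqref{pencil}. This $g$ acts on $V$ by $\beta$, and since $S'$ is injective, it acts on $U$ by $\alpha$.
\end{proof}

\section{Three Subspaces}\label{sec:three}

In this section we prove Theorem \ref{thm3} by the scheme of Sections \ref{sec:compact} and \ref{sec:class}, with the same parameter space $\CX$. A pair $K=(K_1,K_2)$ of operators on a Hilbert space $B$ defines a triple $\CS_K$ in $B\oplus B$:
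\[M_1=B\oplus0,\qquad M_2=\{(x,K_1x):x\in B\},\qquad M_3=\{(x,K_2x):x\in B\}.\]
The morphisms $\CS_K\to\CS_{K'}$ are the operators
\begin{align}\label{mor}
g=\begin{pmatrix}\alpha&\beta\\0&\delta\end{pmatrix}\quad\text{with}\quad
\delta K_i=K_i'(\alpha+\beta K_i),\quad i=1,2.
\end{align}
Call $K$ nondegenerate if $K_1$, $K_2$, and $K_1-K_2$ are injective with dense range. In that case the three subspaces have pairwise zero intersections and pairwise dense sums.

\begin{lem}\label{nondeg}
A generic $K\in\CX$ is nondegenerate. If $K$ and $K'$ are nondegenerate, then a morphism \eqref{mor} with $\alpha=0$ is zero.
\end{lem}

\begin{proof}
Let $D$ stand for one of $K_1,K_2,K_1-K_2$ or their adjoints, and fix $j,N$. Consider the set of $K$ such that $Dx=0$ for some $x$ with $\norm{x}\le N$ and $|\ip{x}{e_j}|\ge1$. It is closed, since balls in $H$ are weakly compact. It misses every $K$ of size $(n,n)$, $n\ge j$, for which $K_1,K_2,K_1-K_2$ are invertible on $H_n$, and such $K$ are dense. This proves the first claim.

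If $\alpha=0$, then $(\delta-K_i'\beta)K_i=0$. As the $K_i$ have dense range, $\delta=K_1'\beta=K_2'\beta$. As $K_1'-K_2'$ is injective, $\beta=0$ and $\delta=0$.
\end{proof}

\begin{prop}\label{triple}
For generic $K\in\CX$, every endomorphism of $\CS_K$ is a scalar. For generic $(K,K')\in\CX\times\CX$, every morphism $\CS_K\to\CS_{K'}$ is zero.
\end{prop}

\begin{proof}
Fix $N$ and vectors $u,v\in H$ with integer coordinates. Let $Z$ be the set of $(K,K')$ that admit a morphism \eqref{mor} with $\norm{g}\le N$ and $|\ip{\alpha u}{v}|\ge1$. The equations \eqref{mor} are preserved when $K,K'$ converge in norm and $g$ converges in the weak operator topology. Hence $Z$ is closed.

If $K$ has size $(m,n)$, the orthogonal projection on $H_n\oplus H_m$ maps each $M_i$ onto $N_i=M_i\cap(H_n\oplus H_m)$. So a morphism between triples of finite size compresses to a morphism between the finite dimensional triples $(N_i)$ and $(N_i')$. Below we take $n$ so large that $u,v\in H_n$.

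First we show that $Z$ is nowhere dense. Any point of $\CX\times\CX$ can be approximated by $(K,K')$ with the following properties. The pair $K$ has size $(n,n)$, and $K_1-K_2$ is invertible on $H_n$. The pair $K'$ has size $(2n,n)$, and $(K_1'\ \ K_2'):H_n\oplus H_n\to H_{2n}$ is invertible. Then
\[N_1\subset N_2+N_3,\qquad N_1'\cap(N_2'+N_3')=0.\]
The compression of any morphism therefore vanishes on $N_1$. Thus $\ip{\alpha u}{v}=0$ and $(K,K')\notin Z$.

Next suppose $u\perp v$. We show that $\{K:(K,K)\in Z\}$ is nowhere dense. Any point of $\CX$ can be approximated by $K$ of size $(n,n)$ with $K_1$ and $K_1-K_2$ invertible on $H_n$. Then $J=I-K_1^{-1}K_2$ is invertible on $H_n$. For $\ez>0$ define $K^\ez$, of size $(n+1,n)$, by
\[K_1^\ez x=K_1x,\qquad K_2^\ez x=K_2x+\ez\ip{Jx}{v}e_{n+1},\qquad x\in H_n.\]
The finite dimensional triple of $K^\ez$ has $N_1+N_2=H_n\oplus H_n$, and so
\[N_4:=N_3\cap(N_1+N_2)=\{(x,K_2x):x\in H_n,\ Jx\perp v\}.\]
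A sum $(y,K_1y)+(x,K_2x)$ lies in $N_1$ exactly when $y=-K_1^{-1}K_2x$, and then it equals $(Jx,0)$. Therefore
\[N_1\cap(N_2+N_4)=\{(w,0):w\in H_n,\ w\perp v\}.\]
This subspace contains $(u,0)$. It is formed from $N_1,N_2,N_3$ by sums and intersections, so the compression of every endomorphism of $\CS_{K^\ez}$ preserves it. Hence $\ip{\alpha u}{v}=0$ and $(K^\ez,K^\ez)\notin Z$. Since $K^\ez\to K$, the claim follows.

Now let $u,v,N$ vary, as in the proof of Theorem \ref{simple}. For generic $(K,K')$ every morphism has $\alpha=0$. For generic $K$ every endomorphism has $\alpha=\lambda I$ with $\lambda\in\C$. Lemma \ref{nondeg}, applied to $g$ and to $g-\lambda I$ respectively, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Part (a) follows from Lemma \ref{nondeg}, Proposition \ref{triple}, and Baire's theorem.

For (b), choose $K,K'\in\CX$ so that $\CS_K$ and $\CS_{K'}$ have only scalar endomorphisms, and no nonzero morphisms in either direction. To a pair $(X,Y)$ on $L$ we assign the triple defined by the operators
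\[\begin{pmatrix}K_1\otimes I&\Xi\\0&K_1'\otimes I\end{pmatrix},\qquad
\begin{pmatrix}K_2\otimes I&0\\0&K_2'\otimes I\end{pmatrix}\]
on $(H\otimes L)\oplus(H\otimes L)$, where now $\Xi=R_0\otimes I+R_1\otimes X+R_2\otimes Y$. Again $t\mapsto I\otimes t$ makes this a faithful functor.

Let \eqref{mor} be a morphism from the triple of $(X,Y)$ to that of $(\hat X,\hat Y)$, and write $\alpha,\beta,\delta$ as $2\times2$ block matrices. The slices of the $(2,1)$ blocks form morphisms $\CS_K\to\CS_{K'}$, so these blocks vanish. The slices of the diagonal blocks then form endomorphisms of $\CS_K$ and $\CS_{K'}$. Hence $\alpha^{kk}=\delta^{kk}=I\otimes t_k$ and $\beta^{kk}=0$ for $k=1,2$. The $(1,2)$ block of the equation \eqref{mor} with $i=1$ becomes
\begin{align*}
(I\otimes t_1)\Xi-\hat\Xi(I\otimes t_2)
={}&(K_1\otimes I)\alpha^{12}-\delta^{12}(K_1'\otimes I)\\
&+(K_1\otimes I)\beta^{12}(K_1'\otimes I).
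\end{align*}
Every slice of the right hand side is compact. The slices of the left hand side are $\sum\lambda_jR_j$, with $\lambda_j$ as in \eqref{slice}. So all $\lambda_j$ vanish, and $t_1=t_2$ is a morphism in $\CP$. The slices of the $(1,2)$ blocks now form morphisms $\CS_{K'}\to\CS_K$, and therefore these blocks vanish as well. Thus $g=I\otimes t_1$, and the functor is full.
\end{proof}

\end{document}
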